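\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mO}{\mathcal{O}}

\title[Bounds beyond log canonical singularities]{Bounds beyond log canonical singularities\\ from symplectic topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Alexeev's boundedness of singularities on degenerations of surfaces of general type past the log canonical range. For fixed $K^2$, only finitely many topological types of weighted homogeneous singularity of bounded genus occur in $\QQ$-Gorenstein degenerations with ample canonical class. In particular, only finitely many types with a rational homology disc smoothing occur. These statements follow from a finiteness theorem for Liouville subdomains of symplectic 4-manifolds with $K=[\omega]$, with no assumption on $b^+$. Boundedness fails once the resolution graph may have two nodes: the sextic in $\PP(1,1,1,2)$ has such degenerations with a single rational singularity of arbitrarily large index.
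\end{abstract}

\maketitle

\section{Introduction}

By a {\em canonically polarised degeneration} we mean a flat projective family of surfaces over a pointed curve, with normal total space, smooth general fibre, and $\QQ$-Cartier relatively ample canonical class. When the central fibre is semi-log-canonical, Alexeev's theorem \cite{Al} bounds its singularities in terms of $K^2$. Evans and Smith \cite{ES} showed that, for Wahl singularities and $p_g>0$, the bound has a symplectic explanation: only finitely many of the Milnor fibres $B_{p,q}$ embed in the general fibre.

A Milnor fibre embeds whether or not the singularity is log canonical. One can therefore ask which singularities are bounded for symplectic reasons, and whether these include singularities to which Alexeev's theorem does not apply. That is the subject of this paper.

To state the results, take the minimal good resolution of a normal surface singularity, with exceptional curve $C=C_1+\cdots+C_\ell$. Let $g_j$ be the genus of $C_j$, and put $b_j=-C_j^2$ and $d_j=C_j\cdot(C-C_j)$. The {\em log discrepancies} $a_j$ are defined by requiring $K+\sum(1-a_j)C_j$ to have degree zero on each component. We define the {\em size} $s$ and the {\em excess} $\nu$ of the singularity by
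\[s=\max\Big(\sum_j\big(2g_j+|d_j-2|\big),\ \max_j|a_j|\Big),\qquad \nu=\sum_{a_j<0}\max(b_j-2,0).\]
Neither number bounds the length $\ell$. Indeed, every log canonical singularity has $s\leq6$ and $\nu=0$. A {\em node} is a curve with $g_j>0$ or $d_j\geq 3$. The graph is {\em star-shaped} if it is a tree with at most one node, as it is for every weighted homogeneous singularity.

\begin{theo}\label{theo:alg}
Fix $N$. Consider the normal singular points on central fibres of canonically polarised degenerations with $K^2\leq N$, whose links have first Betti number at most $N$. Only finitely many resolution graphs occur among
\begin{enumerate}
\item[(a)] those of excess at most $N$;
\item[(b)] those whose graph is star-shaped.
\end{enumerate}
\end{theo}

\begin{rema}
Nothing is assumed about the rest of the central fibre. The bound on the Betti number is needed, because a regular surface degenerates to the cone over a pluricanonical curve of any large degree. Given that bound, part (a) says that a set of these graphs is finite exactly when its excess is bounded.
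\end{rema}

\begin{rema}
Singularities with a rational homology disc smoothing are rational, and they were recently shown to be weighted homogeneous \cite{BPSS,PS}, so part (b) covers all of them. Besides the Wahl singularities they form several infinite families \cite{SSW,BS}, almost all of whose members fail to be log canonical. Canedo and Urz\'ua \cite{CU1,CU2} study them on degenerations of elliptic surfaces and of the plane. We know of no earlier bound for them in general type.
\end{rema}

The hypothesis in (b) cannot be relaxed to allow a second node, even for rational singularities.

\begin{theo}\label{theo:example}
The smooth sextic surfaces in $\PP(1,1,1,2)$, which have $K^2=3$, admit canonically polarised degenerations whose central fibre has a single singular point, of arbitrarily large Cartier index. These singularities are rational, their graphs have at most two nodes, and their size is at most $6$.
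\end{theo}

The finiteness in Theorem \ref{theo:alg} comes from symplectic topology. The link of a singularity always carries its canonical contact structure, which depends only on the graph \cite{CNP}.

\begin{theo}\label{theo:main}
Fix $N$. Let $(X,\omega)$ be a closed symplectic 4-manifold with $K_X=[\omega]$ and Betti numbers at most $N$. Let $M\subset X$ be a symplectically embedded Liouville domain whose boundary is the link of a normal surface singularity of size at most $N$. Suppose that either
\begin{enumerate}
\item[(a)] the excess is at most $N$, or
\item[(b)] the resolution graph is star-shaped.
\end{enumerate}
Then the resolution graph belongs to a finite set depending only on $N$.
\end{theo}

\begin{rema}
The domain $M$ need not be a Milnor fibre. Part (a) includes all quotient, simple elliptic and cusp singularities. By Proposition \ref{prop:size} below, part (b) includes every rational homology ball which is a Milnor fibre. Thus the finiteness conjectured by Khodorovskiy \cite{Kh} for the balls $B_{p,1}$ holds for all these balls, and the hypothesis $b^+>1$ of \cite{ES} is unnecessary. If $b^+=1$ then $K_X^2>0$ already bounds the Betti numbers, so one finite list serves for all such $X$. In contrast, Theorem \ref{theo:example} gives a single symplectic manifold with $K=[\omega]$ containing Milnor fibres of infinitely many rational singularities.
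\end{rema}

\begin{rema}
Our proof ends with a compactness argument and gives no explicit constant. For Wahl singularities with $p_g>0$, the linear bounds of \cite{ES} and of Rana and Urz\'ua \cite{RU} are more precise.
\end{rema}

\begin{rema}
The plan of finding a bounded birational model and then comparing log discrepancies along a sequence comes from Alexeev \cite{Al}; see also \cite{AM,HMX}. Those arguments need log canonical pairs with coefficients satisfying the descending chain condition, and here we have neither property. The count in Section \ref{sct:bad} develops the count of exceptional curves in \cite{Ra,ES}. Section \ref{sct:star} uses Pinkham's compactification \cite{Pi}, glued on symplectically as in \cite{BS}.
\end{rema}

\subsection{Structure of the paper}

In Section \ref{sct:basics} we replace $M$ by the resolution, obtaining a closed symplectic manifold $S$ which contains $C$. In Section \ref{sct:curves} we recall the input from Seiberg--Witten theory and describe a way of blowing down which uses only intersection numbers. It requires a nef class of bounded degree, which we find in Section \ref{sct:towards}.

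In Section \ref{sct:bad} we show that $C$ arises from one of finitely many configurations by a sequence of blow-ups, all but boundedly many of which are at crossings. In Section \ref{sct:length} we bound the number of remaining blow-ups, proving Theorem \ref{theo:main}(a). In Section \ref{sct:star} we apply Section \ref{sct:bad} to a compactification of $M$ to bound the excess of a star-shaped graph, which proves part (b).

Theorems \ref{theo:alg} and \ref{theo:example} are proved in Sections \ref{sct:alg} and \ref{sct:example}.

\section{Basic notions}\label{sct:basics}

\subsection{Pairs}

Homology is taken modulo torsion and identified with cohomology. Given a tame almost complex structure $J$, a {\em curve} is a $J$-holomorphic curve. A class is {\em effective} if it is a sum, possibly empty, of irreducible curves. It is {\em nef} if it has nonnegative degree on every curve.

\begin{defi}\label{defi:pair}
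A {\em pair} consists of a closed symplectic 4-manifold $S$ with a tame $J$, a connected normal crossing union $C=\sum_{j=1}^\ell C_j$ of embedded curves, and rational numbers $a_j$, such that:
\begin{enumerate}
\item the class $P=K+\sum(1-a_j)C_j$ is nef, and $P\cdot C_j=0$ for all $j$;
\item every sphere in $C$ which meets at most two other components, once each, has square at most $-2$.
\end{enumerate}
We define $g_j,b_j,d_j$ and the size as before. A collection of pairs is {\em controlled} if the size, $P^2$, $b_1(S)$, $b^+(S)$ and $b_2(S)-\ell$ are bounded.
\end{defi}

From now on, {\em bounded} means bounded uniformly over the collection being discussed. Condition (1) and adjunction give $K\cdot P=P^2$ and
\begin{equation}\label{eq:adj}
b_ja_j-\sum_{i\neq j}(C_i\cdot C_j)a_i=2-2g_j-d_j.
\end{equation}
Let $p_a$ be the arithmetic genus of $C$, so that $2p_a-2=\sum(2g_j+d_j-2)$.

\begin{lemm}\label{lemm:variation}
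In a controlled collection, the dual graph of $C$ is a union of boundedly many paths along which $a_j$ is monotone. The numbers $p_a$, $\sum_{\mathrm{edges}}|a_i-a_j|$, $\#\{j:b_j<2\}$ and $K\cdot(K+C)$ are bounded.
\end{lemm}
\begin{proof}
The size bounds $p_a$, and hence the first Betti number of the graph. A sphere with $d_j=2$ and $b_j<2$ meets one component twice, so there are boundedly many of these. Thus, apart from boundedly many vertices, the graph consists of boundedly many chains on which $a_{j-1}+a_{j+1}=b_ja_j$ with $b_j\geq2$. Once such a sequence moves away from zero it continues to do so, so it has at most two monotone pieces. Finally, summing \eqref{eq:adj} gives $\sum(b_j-d_j)a_j=2-2p_a$, whence
\[K\cdot(K+C)=P^2+\sum a_j(b_j-2+2g_j)=P^2+2-2p_a+\sum a_j(2g_j+d_j-2).\qedhere\]
\end{proof}

When $C$ is negative definite we often use the {\em negativity lemma}: a real combination of the $C_j$ which has nonpositive degree on each $C_j$ has nonnegative coefficients.

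\begin{lemm}\label{lemm:aleq1}
On a minimal good resolution, $a_j\leq1$ for all $j$.
\end{lemm}
\begin{proof}
On the minimal resolution this follows from the negativity lemma. Suppose that its exceptional curve fails to have simple normal crossings at a point, and let $C^\circ$ be the union of the components through that point. By adjunction, $K+C^\circ$ has nonnegative degree on all exceptional curves. By the negativity lemma, the components of $C^\circ$ have $a_j\leq0$. The same then holds for every curve obtained by repeatedly blowing up singular points over this point.
\end{proof}

\subsection{Resolving symplectically}

Let $M\subset X$ be as in Theorem \ref{theo:main}, and put $Y=\partial M$. Let $U$ be the resolution of a small Milnor neighbourhood of the singularity, and let $\rho$ be the squared distance from the singular point. There are $z_j>0$ and a closed form $\theta$, supported near $C$ and dual to $-\sum z_jC_j$, such that $dd^c\rho+\theta$ is K\"ahler. After rescaling $U$ and inserting a piece of the symplectisation of $Y$, we can glue $U$ to $V=X\setminus M$. Call the result $(S,\omega_S)$, and choose a tame $J$ making $C$ holomorphic.

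\begin{lemm}\label{lemm:resolve}
With the log discrepancies as coefficients, the pairs $(S,C)$ form a controlled collection. We have $P^2=K_X^2$, and $P\cdot F>0$ for each irreducible curve $F\not\subset C$.
\end{lemm}
\begin{proof}
The intersection form of $U$ is nondegenerate, so $H^1(U;\RR)\to H^1(Y;\RR)$ is onto. By Mayer--Vietoris, a class in $H^2(S;\RR)$ is therefore determined by its restrictions to $U$ and $V$. Both $P$ and $[\omega_S]+\sum z_jC_j$ (with the $z_j$ rescaled) restrict to zero on $U$ and to $[\omega]$ on $V$, so they are equal. This gives $P\cdot F>0$. It also shows that $P$ is represented by a form which equals $\omega$ on $V$ and has a primitive on the rest of $S$ extending the Liouville form along $Y$. Stokes' theorem gives $P^2=\int_X\omega^2$.

The size bounds $b_1(Y)$, so Mayer--Vietoris bounds the Betti numbers of $M$ and $V$, and then $b_1(S)$ and $b_2(S)-\ell$. Finally $b^+(S)\leq b_2(S)-\ell$, and $K_X^2=2e(X)+3\sigma(X)$ is bounded.
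\end{proof}

We call these {\em resolution pairs}. Note that $P^2$ is a positive integer.

\section{Holomorphic curves and blowing down}\label{sct:curves}

\subsection{Existence of curves}

Write $I(L)=L\cdot(L-K)$. We use the following consequence of Seiberg--Witten theory.

\begin{theo}[Taubes \cite{Ta}, Li--Liu \cite{LL}]\label{theo:SW}
Let $S$ be a closed symplectic 4-manifold with a tame $J$.
\begin{enumerate}
\item If $b^+>1$ then $K$ is effective.
\item Suppose $b^+=1$. Let $L$ be an integral class such that $K-L$ is not effective and $I(L)\geq b_1(S)+2r$, where $r\geq0$. Then $L$ is represented by a curve through any $r$ points.
\end{enumerate}
\end{theo}

Part (2) combines the symmetry \cite[Lemma 2.3]{LL}, the wall-crossing formula \cite[Lemma 3.3(1)]{LL}, the equivalence with Gromov invariants \cite[\S2.3]{LL} and Gromov compactness.

For a pair, we take $J$ generic among the tame structures making $C$ holomorphic (see \cite{MO}). Distinct irreducible curves intersect nonnegatively, and each satisfies $F^2+K\cdot F\geq-2$. By genericity, an irreducible $F\not\subset C$ has $I(F)\geq0$, and only countably many have $I(F)=0$. In particular $F^2\geq-1$.

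Call such an $F$ {\em moving} if $I(F)\geq2$. A moving curve has $F^2\geq0$, so it is nef, and if $F^2=0$ then $K\cdot F=-2$. At most one irreducible curve in its class passes through $F^2+1$ given points. Choosing points one at a time, we can thus arrange that every irreducible curve $F$ through one of them is moving and contains at most $F^2+1$ of them. We call such points {\em general}.

\subsection{Blowing down numerically}

\begin{prop}\label{prop:mmp}
Let $H$ be a nef integral class with $K+H$ effective. There are irreducible curves $D_1,\ldots,D_k$ and effective classes $E_1,\ldots,E_k$ with the following properties, where $x'=x+\sum(x\cdot E_i)E_i$.
\begin{enumerate}
\item $E_i\cdot E_j=-\delta_{ij}$, $K\cdot E_i=-1$ and $H\cdot E_i=0$.
\item $E_i=D_i+\sum_{j<i}(D_i\cdot E_j)E_j$, and $D\cdot E_i\geq0$ for every irreducible curve $D\neq D_i$.
\item $K'+H$ is nef and $(K'+H)^2\geq0$.
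\end{enumerate}
\end{prop}
\begin{proof}
Suppose we have curves satisfying (1) and (2), so that $x\mapsto x'$ is the projection orthogonal to them. Suppose an irreducible curve $D$ has $(K+H)\cdot D'<0$. Then $D$ is not one of the $D_i$, and $D'$ is effective. By (2), $D'$ has nonnegative degree on each irreducible curve other than $D$. It is not nef, because $K+H$ is effective. Hence $D'^2=D'\cdot D<0$. Also $K\cdot D'<0$, since $H$ is nef. With $m_i=D\cdot E_i$ we have
\begin{equation}\label{eq:genus}
D'^2+K\cdot D'=D^2+K\cdot D+\sum m_i(m_i-1)\geq-2.
\end{equation}
So $D'^2=K\cdot D'=-1$ and $H\cdot D'=0$, and we may append $D_{k+1}=D$ and $E_{k+1}=D'$. The process stops after at most $b_2(S)$ steps. Then $K'+H$ is nef, and $(K'+H)^2=(K'+H)\cdot(K+H)\geq0$.
\end{proof}

Apply this to a pair. Call the $D_i$ {\em exceptional} and the remaining components of $C$ {\em base curves}. Let $\mD$ be the set of all these curves. A {\em support} of $D_i$ is a curve $D\in\mD$ with $D\cdot E_i>0$, and this number is its {\em multiplicity}. One should think of the supports as the curves through the point which is blown up to create $D_i$. Let $t_i$ be the sum of their multiplicities.

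By \eqref{eq:genus}, an exceptional curve has multiplicity one whenever it is a support. An exceptional curve outside $C$ is called {\em terminal}. It has square at least $-1$, so it equals its class $E_i$ and supports nothing.

For a function $\alpha\colon\mD\to\RR$, put $R_\alpha=K+\sum(1-\alpha(D))D$. Then
\begin{equation}\label{eq:rec}
\alpha(D_i)=2-t_i+\sum_{D\text{ supports }D_i}(D\cdot E_i)\,\alpha(D)+R_\alpha\cdot E_i.
\end{equation}
We extend $a$ by the value $1$ on terminal curves. Then $R_a=P$, and $R_a\cdot E_i\geq0$.

\subsection{Nesting}

Give base curves {\em depth} zero. The depth of an exceptional curve is one more than the largest depth of a support, or $1$ if there are none. Call an exceptional curve {\em simple} if it has at most two supports, each of multiplicity one.

\begin{lemm}\label{lemm:nest}
\begin{enumerate}
\item If two curves of $\mD$ meet, or support a common curve, then either both are base curves or one supports the other.
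\item A curve of depth at least $2$ has a unique deepest support, its {\em parent}. Its other supports also support the parent, with at least the same multiplicity.
\item An exceptional curve without children has square $-1$. If it is also simple, it is terminal.
\item If the parent and grandparent of a curve are simple, so is the curve.
\end{enumerate}
\end{lemm}
\begin{proof}
If $D$ is a base curve, or $D=D_h$ with $h>i$, then
\begin{equation}\label{eq:prox}
D\cdot E_i=D\cdot D_i+\sum_{j<i}(D\cdot E_j)(D_i\cdot E_j),
\end{equation}
and all terms are nonnegative. This proves (1) and (2).

If $D_i$ supports any curves, then by (2) it is the parent of the shallowest. So a childless curve equals $E_i$, and the only curves of $\mD$ it meets are its supports. Now (3) follows from Definition \ref{defi:pair}(2).

In (4), all multiplicities are one by (2). Suppose the curve has three supports: its parent, its grandparent and a third curve $D$. Then $D$ and the grandparent both support two common curves. By \eqref{eq:prox}, $D$ supports the grandparent with multiplicity at least two, a contradiction.
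\end{proof}

\section{Towards a bound}\label{sct:towards}

\begin{prop}\label{prop:H}
Resolution pairs of bounded excess carry nef integral classes $H$ such that $K+H$ is effective and $H^2$, $K\cdot H$, $C\cdot H$ and $P\cdot H$ are bounded.
\end{prop}

If $b^+(S)>1$ we take $H=0$. For the rest of this section assume $b^+(S)=1$, and write $v=P^2$. For a nef class $F$, let $\bar F=F+\sum h_jC_j$ be its projection orthogonal to the components of $C$. By the negativity lemma $h_j\geq0$, and since $b^+=1$ we have
\begin{equation}\label{eq:hodge}
F^2+\sum h_j\,F\cdot C_j=\bar F^2\leq(P\cdot F)^2/v.
\end{equation}

\begin{lemm}\label{lemm:degree}
If $F$ is a moving curve and $P\cdot F$ is bounded, then so are $F^2$, $K\cdot F$ and $C\cdot F$.
\end{lemm}
\begin{proof}
By \eqref{eq:hodge}, $F^2$ is bounded, and $-2-F^2\leq K\cdot F\leq F^2$. From $\bar F\cdot C_j=0$ we get $b_jh_j\geq F\cdot C_j$. So \eqref{eq:hodge} bounds the sum of the $F\cdot C_j$ over the curves with $b_j\leq2$.

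By \eqref{eq:adj} and Lemma \ref{lemm:aleq1}, $b_j(1-a_j)\geq b_j-2$. So $1-a_j\geq1/3$ when $b_j\geq3$. The sum $\sum(1-a_j)F\cdot C_j=P\cdot F-K\cdot F$ is bounded and has nonnegative terms, which deals with these curves.
\end{proof}

\begin{lemm}\label{lemm:moving}
There is a moving curve $F$ with $P\cdot F$ bounded.
\end{lemm}
\begin{proof}
For $m\geq1$ let $q_j\in[0,1)$ be the fractional part of $ma_j$. The class $L=K+mP+\sum q_jC_j$ is integral, and
\[I(L)=m(m+1)v+\sum_j\big((b_j-2)q_j(1-q_j)+2g_jq_j+(d_j-2)q_j^2\big)-\sum_{\mathrm{edges}}(q_i-q_j)^2.\]
By Lemma \ref{lemm:variation}, the middle sum is bounded below. Along a path on which $a_j$ is monotone, both $ma_j$ and its integer part are monotone, so the total variation of $q_j$ is at most $4mN+1$. Hence $I(L)\geq m^2-cm$ with $c$ bounded.

Choose a bounded $m$ with $I(L)\geq b_1(S)+2$. The class $K-L$ is not effective, since $P\cdot(K-L)<0$. By Theorem \ref{theo:SW}, $L$ has a representative through a general point. A component $F$ through that point is moving, and $P\cdot F\leq P\cdot L=(m+1)v$.
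\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
It suffices to find a nef and effective class $H_0$ with $H_0^2>0$ for which the four numbers are bounded. Indeed, Theorem \ref{theo:SW} then shows that $K+nH_0$ is effective for a bounded $n>0$.

Take $F$ from Lemma \ref{lemm:moving}. If $F^2>0$, put $H_0=F$. Otherwise $F^2=0$ and $K\cdot F=-2$, and there are two cases.

{\em Case 1: $C\cdot F\leq2$.} Since $0<P\cdot F=-2+C\cdot F-\sum a_jC_j\cdot F$, some $C_j$ with $a_j<0$ meets $F$. The excess bounds $b_j$, and we put $H_0=C_j+(b_j+1)F$.

{\em Case 2: $C\cdot F\geq3$.} Put $n=p_a+b_1(S)+1$ and $L=K+C+nF$. Then $P\cdot(K-L)<0$ and
\[I(L)=2p_a-2+n(2\,C\cdot F-2)\geq b_1(S)+2(n+p_a).\]
So $L$ has a representative through $n+p_a$ general points. If a moving component $F_1$ has $F\cdot F_1>0$, put $H_0=F+F_1$. Its degrees are bounded by Lemma \ref{lemm:degree}, since $P\cdot F_1\leq v+nP\cdot F$.

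Otherwise each moving component is proportional to $F$, because $b^+=1$. It then has square zero and canonical degree $-2$, so it lies in the class $F$ and contains at most one of the points. Therefore $K+C-p_aF$ is effective. Cancelling common components, we get
\[K+C^\circ=G+p_aF,\]
where $C^\circ\subset C$, and $G$ is effective and shares no component with $C^\circ$. Intersecting with $F$ gives $C^\circ\cdot F\geq2$. Intersecting with $C^\circ$ then gives $(K+C^\circ)\cdot C^\circ\geq2p_a$. But any nonempty subcurve of $C$ has $(K+C^\circ)\cdot C^\circ\leq2p_a-2$, a contradiction.
\end{proof}

\section{Bounding bad curves}\label{sct:bad}

In this section we take any controlled collection of pairs, equipped with nef integral classes $H$ such that $K+H$ is effective and $H^2$, $K\cdot H$ and $C\cdot H$ are bounded. We do not assume that $C$ is negative definite. Apply Proposition \ref{prop:mmp}. Call an exceptional curve {\em good} if it lies in $C$, is simple and has two supports, and {\em bad} otherwise.

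\begin{lemm}\label{lemm:free}
The number of exceptional curves in $C$ with $t_i\leq1$ is bounded.
\end{lemm}
\begin{proof}
Let $\Gamma_i$ be the graph whose vertices are the base curves and $D_k,\ldots,D_i$. Its edges record the intersection numbers of their projections orthogonal to $E_1,\ldots,E_{i-1}$. Thus $\Gamma_1$ is the dual graph of $\mD$. To pass from $\Gamma_{i+1}$ to $\Gamma_i$, we join a new vertex $D_i$ to each support according to its multiplicity, and delete $mm'$ edges between any two supports of multiplicities $m$ and $m'$. In particular the supports are pairwise adjacent in $\Gamma_{i+1}$, so different connected components never merge.

Suppose $D_i\subset C$ and $t_i=0$. As $C$ is connected, $D_i$ is the only curve of $C$ in $\Gamma_i$. This happens for at most one $i$.

Suppose $D_i\subset C$ and $t_i=1$, with support $D$. The edge from $D$ to $D_i$ is a separating edge of $\Gamma_i$. Each further step either leaves a separating edge separating, or subdivides it into two such edges. So our edge becomes a path of separating edges in $\Gamma_1$, and the paths for different $i$ have no edge in common. The path lies in $C$, because $C$ is connected. By \eqref{eq:rec}, $a(D_i)\geq a(D)+1$. So each path contributes at least $1$ to the total variation of $a$, which is bounded by Lemma \ref{lemm:variation}.
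\end{proof}

\begin{prop}\label{prop:bad}
The numbers of base curves and of bad curves are bounded. So are the $t_i$, $K'^2$, and the numbers $K\cdot C_j'$ and $C_i'\cdot C_j'$.
\end{prop}
\begin{proof}
Since $(K'+H)^2\geq0$, the number $K'^2=K^2+k$ is bounded below. The orthogonal complement of the $E_i$ has rank
\begin{equation}\label{eq:rank}
b_2(S)-k=4-4b_1(S)+6b^+(S)-K'^2,
\end{equation}
so this rank and $K'^2$ are both bounded. Next,
\[K\cdot(K+C)-K'^2+H\cdot C=\sum_j(K'+H)\cdot C_j+\sum_i(C\cdot E_i-1).\]
The left side is bounded, and the terms of the first sum are nonnegative. If $D_i$ is terminal then $C\cdot E_i=t_i$, which is at least $1$ because $P\cdot D_i\geq0$. Otherwise $C\cdot E_i=t_i-1$. By Lemma \ref{lemm:free}, the negative terms of the second sum have bounded total. It follows that $\sum|C\cdot E_i-1|$, the $t_i$ and the numbers $K\cdot C'_j=K'\cdot C_j$ are bounded.

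For a base curve $C_j$, let $d'_j$ be its valence in the connected graph $\Gamma_{k+1}$, and define $g'_j\geq 0$ by $2g_j'-2=C_j'^2+K\cdot C'_j$. Then
\[2g'_j-2+d'_j=2g_j-2+d_j+\sum_i(C\cdot E_i-1)(C_j\cdot E_i).\]
So $\sum|2g'_j-2+d'_j|$ is bounded. This bounds $\sum g'_j$ and all the numbers $C_i'\cdot C'_j$. It also shows that, apart from boundedly many vertices, $\Gamma_{k+1}$ consists of boundedly many chains. The intersection matrix of a chain with $n$ vertices has rank at least $n-1$. By \eqref{eq:rank}, the number $\ell'$ of base curves is therefore bounded.

The number of terminal curves is $k-(\ell-\ell')\leq b_2(S)-\ell+\ell'$, which is bounded. Any other bad curve either has $C\cdot E_i\neq1$, or has a support of multiplicity two and so contributes to $\sum g'_j$ by \eqref{eq:genus}. There are boundedly many of each kind.
\end{proof}

\begin{coro}\label{coro:depth}
The number of curves of any one depth is bounded, independently of the depth. There is a bounded $T_0$ such that every curve of depth greater than $T_0$ is simple.
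\end{coro}
\begin{proof}
Distinct exceptional curves of the same depth have distinct childless descendants (possibly themselves), and these are bad by Lemma \ref{lemm:nest}(3). By Lemma \ref{lemm:nest}(4), a curve which is not simple cannot have two consecutive simple ancestors. Its depth is therefore bounded in terms of the number of bad curves.
\end{proof}

\section{Bounding the length}\label{sct:length}

We now prove Theorem \ref{theo:main}(a). Equip the resolution pairs with the classes $H$ of Proposition \ref{prop:H}. The {\em type to depth $T$} of a pair consists of
\begin{itemize}
\item the curves of depth at most $T$, numbered within each depth, with a record of which are terminal and of all multiplicities among them;
\item the intersection numbers among $K'$, $H$ and the $C'_j$.
\end{itemize}
By Section \ref{sct:bad}, there are finitely many types to each depth. The full type determines the resolution graph, so it suffices to bound the depth.

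Suppose the depth is unbounded. By a diagonal argument there is a sequence of pairs $S_n$, all with the same $P^2=v$ and with depth tending to infinity, whose types to each fixed depth are eventually constant. These types fit together into an infinite {\em limit type}. We will transplant the log discrepancies of one member of the sequence to a much later member, and deduce that the later one has $P^2>v$.

\subsection{Branches}

The limit has finitely many bad curves, and boundedly many curves of each depth. Good curves have children. So beyond some depth, which we take to exceed $T_0$, every curve of the limit is good and has exactly one child. These curves form finitely many infinite {\em branches}.

Along a branch, write $A_t$ for the curve of depth $t$. The supports of $A_{t+1}$ are $A_t$ and one other curve $O_t$. By Lemma \ref{lemm:nest}(2), $O_{t+1}$ is either $O_t$ or $A_t$. In the second case we say that the branch {\em turns} at $t$.

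\begin{lemm}\label{lemm:branch}
Let $T$ be sufficiently large, and let $a$ be the log discrepancy function of a pair agreeing with the limit to depth $T$. Then on each branch, either
\begin{enumerate}
\item $O_t=O_T$ for all $t\geq T$, and $a(O_T)\geq0$; or
\item $a(A_T)\geq0$ and $a(O_T)\geq0$.
\end{enumerate}
\end{lemm}
\begin{proof}
Suppose the branch turns finitely often, so that $O_t$ is eventually a fixed curve $O$. For large $T$, this curve supports so many curves of depth at most $T$ that $O^2<-N-2$. The excess is at most $N$, so $a(O)\geq0$.

Suppose the branch turns infinitely often. If it turns at $t\leq T-2$, then $A_t$ supports $A_{t+1}$ and $A_{t+2}$, so $A_t^2\leq-3$. At most $N$ of these curves have $a<0$. For large $T$ there are therefore consecutive turns $t<u\leq T-2$ with $a(A_t),a(A_u)\geq0$. Now $O_u=A_t$, and \eqref{eq:rec} gives $a(A_{r+1})\geq a(A_r)+a(O_r)$. By induction $a(A_r),a(O_r)\geq0$ for $u\leq r\leq T$.
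\end{proof}

\subsection{Transplanting}

Fix such a $T$, and fix $m$ such that $S_m$ agrees with the limit to depth $T+1$. Let $S_n$ be any member which agrees with the limit to depth $T$. Define a function $\alpha$ on its curves as follows. Up to depth $T$, it equals the log discrepancy function of $S_m$. On deeper curves it is defined by \eqref{eq:rec} and the condition $R_\alpha\cdot E_i=0$.

The class $R_\alpha$ equals its projection orthogonal to the $E_i$ of depth greater than $T$. So $R_\alpha^2$, $R_\alpha\cdot(K'+H)$ and the degrees of $R_\alpha$ on curves of depth at most $T$ depend only on the type to depth $T$. They can be computed on $S_m$, where
\[R_\alpha=P+\sum_{\operatorname{depth}D_i>T}(P\cdot E_i)E_i.\]
This shows that $R_\alpha\cdot D\geq0$ for all $D\in\mD$, the degree on deeper curves being zero. Moreover $S_m$ has a childless curve of depth greater than $T$. This curve is terminal, so $P$ is positive on it by Lemma \ref{lemm:resolve}. Therefore
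\begin{equation}\label{eq:gain}
R_\alpha^2>v.
\end{equation}

The $E_i$ are sums of exceptional curves, so $K'=R_\gamma$ for a function $\gamma\geq1$ which equals $1$ on base curves. For $0<\epsilon<1$ put
\[\alpha_\epsilon=(1-\epsilon)\alpha+\epsilon\gamma,\qquad R^\epsilon=(1-\epsilon)R_\alpha+\epsilon(K'+H),\qquad P^\epsilon=P+\epsilon\bar H.\]
Both classes have nonnegative degree on $\mD$. The square of $R^\epsilon$ is independent of $n$. By \eqref{eq:hodge}, or because $H=0$, we have $(P^\epsilon)^2\leq v+c\epsilon$ with $c$ bounded. By \eqref{eq:gain} we can fix $\epsilon$ so that, for all these $n$,
\begin{equation}\label{eq:wrong}
(R^\epsilon)^2>(P^\epsilon)^2.
\end{equation}

\begin{lemm}\label{lemm:terminal}
For large $n$, we have $\alpha_\epsilon\geq1$ on every terminal curve of $S_n$.
\end{lemm}
\begin{proof}
The recursion \eqref{eq:rec} also defines $\alpha_\epsilon$ on the limit type, and for $t\geq T$ it reads
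\[\alpha_\epsilon(A_{t+1})=\alpha_\epsilon(A_t)+\alpha_\epsilon(O_t).\]
In both cases of Lemma \ref{lemm:branch}, it follows that $\alpha_\epsilon(O_t)\geq\epsilon$ for all $t\geq T$. So $\alpha_\epsilon(A_t)\to\infty$. Choose $T_1>T$ such that each curve of depth $T_1$ has the following property: $\alpha_\epsilon$ is at least $1$ on the curve and is positive on its supports.

Let $S_n$ agree with the limit to depth $T_1$. Any deeper curve of $S_n$ is simple. Its value is the value of its parent, plus either $1$ or the value of a support of its parent. By induction all deeper curves have the same property. There are no terminal curves with depth in $(T,T_1]$, and on those of depth at most $T$ we have $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(a)]
Take $n$ as in Lemma \ref{lemm:terminal}. We have
\[P^\epsilon-R^\epsilon=\sum_{D\in\mD}\big(\alpha_\epsilon(D)-a(D)\big)D+\epsilon(\bar H-H).\]
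This is a combination of the curves in $\mD$, whose coefficients on terminal curves are nonnegative. It has nonpositive degree on each $C_j$, since $P^\epsilon\cdot C_j=0$. The part supported on $C$ therefore also has nonpositive degree on each $C_j$. By the negativity lemma, all the coefficients are nonnegative. Hence
\[(P^\epsilon)^2-(R^\epsilon)^2=(P^\epsilon+R^\epsilon)\cdot(P^\epsilon-R^\epsilon)\geq0,\]
contradicting \eqref{eq:wrong}.
\end{proof}

\section{Star-shaped graphs}\label{sct:star}

In Theorem \ref{theo:main}, the class $K_X=[\omega]$ vanishes in $H^2(M;\RR)$, and the Betti numbers of $M$ are bounded. So part (b) follows from part (a) and the next statement.

\begin{prop}\label{prop:star}
Suppose the link of a singularity with star-shaped graph has a Liouville filling $M$ with torsion canonical class. Then the excess is bounded in terms of the size and the Betti numbers of $M$.
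\end{prop}

\subsection{The compactified filling}

Let $N$ bound the size. Suppose the central curve has genus $g$ and square $-b$, and that there are $d$ arms, with continued fractions $n_i/q_i$. The central log discrepancy is $-\lambda$, where
\[\lambda=\chi/\eta,\qquad\chi=2g-2+\sum(1-1/n_i),\qquad \eta=b-\sum q_i/n_i>0.\]
If $\chi\leq0$ the singularity is log canonical and there is nothing to prove. Otherwise $\chi\geq1/42$, so $\eta\geq1/(42N)$.

The link has a concave filling which is a neighbourhood of the dual configuration $B$. This is the resolved curve at infinity of a weighted homogeneous singularity with the given graph \cite{Pi}. Its central curve $B_0$ has genus $g$ and square $b-d$, and its arms have continued fractions $n_i/(n_i-q_i)$. Glue it to $M$, obtaining a closed symplectic manifold $Z$.

We define coefficients on $B$ arm by arm. For an arm $[b_1,\ldots,b_r]$ of the singularity, take vectors $u_0,\ldots,u_{r+1}\in\ZZ^2$, with $u_0,u_1$ a basis and $u_{j-1}+u_{j+1}=b_ju_j$. By \eqref{eq:adj}, the log discrepancies are the values $\phi(u_j)$ of the linear function with $\phi(u_0)=-\lambda$ and $\phi(u_{r+1})=1$.

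The dual arm resolves the cone spanned by $-u_0$ and $u_{r+1}$. By Riemenschneider's rule \cite{Ri}, its vectors are found by starting at $-u_0$ and adding $u_1,\ldots,u_r$ in order. Each $u_j$ is added $b_j-2$ times, with one extra step for $j=1$ and one for $j=r$. The last step arrives at $u_{r+1}$. Give each curve of the dual arm the value of $\phi$ on its vector, and give $B_0$ the value $\lambda$.

These coefficients, which we again call $a$, lie in $(0,\max(\lambda,1)]$. They satisfy \eqref{eq:adj} on the arms by linearity, and the equation at $B_0$ is the original equation at the central curve. So the associated class $P$ vanishes near $B$, and it vanishes on $M$ by hypothesis. The intersection form of $B$ is nondegenerate, so $P=0$ as in Lemma \ref{lemm:resolve}. By Mayer--Vietoris, and since the arms are negative definite, the pairs $(Z,B)$ are controlled.

The $j$ with $\phi(u_j)<0$ form an initial segment. So, up to an error of one, the contribution of an arm to the excess is at most the number of steps for which $a$ strictly decreases as we move out from $B_0$ along the dual arm. We will bound this number.

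\subsection{A nef class of bounded degree}

\begin{lemm}\label{lemm:centre}
The number $B_0^2$ is bounded.
\end{lemm}
\begin{proof}
It is at least $1-d$. Suppose that $n=B_0^2$ is large. Then $B_0$ is nef and $K\cdot B_0<0$, so $b^+(Z)=1$ by Theorem \ref{theo:SW}. As $I(K+2B_0)=2(n+2g-2)$, the class $K+2B_0$ is effective. Apply Proposition \ref{prop:mmp} with $H=2B_0$. The class $L=K'+2B_0$ is nef, and by \eqref{eq:rank},
\[0\leq L^2=K'^2+8g-8\leq8g+1,\qquad I(L)=2(n+2g-2),\qquad(K-L)\cdot B_0<0.\]
So $L$ has a representative through more than $L^2(L^2+1)$ general points. A moving component $F$ has $F^2\leq L\cdot F\leq L^2$, and so contains at most $L^2+1$ of the points. Hence there are more than $L^2$ moving components, and one of them has $L\cdot F=0$. It has $F^2=0$ and $K\cdot F=-2$, and it is proportional to $L$ because $b^+=1$. It is therefore orthogonal to the $E_i$, and $L\cdot F=0$ gives $B_0\cdot F=1$.

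The class $B_0-2F$ is effective, because $I(B_0-2F)=2n-2g-6$ and $(K-B_0+2F)\cdot F<0$. It has negative degree on any arm curve which meets $F$, so all such curves are among its components. Its degree on $F$ is $1$, so $B\cdot F\leq2$. As all coefficients are positive, $P\cdot F<-2+B\cdot F\leq0$. This contradicts $P=0$.
\end{proof}

\begin{lemm}\label{lemm:HZ}
There is a nef integral class $H$ on $Z$, with $H\cdot B_0>0$ and $K+H$ effective, such that $H^2$, $K\cdot H$ and $B\cdot H$ are bounded.
\end{lemm}
\begin{proof}
For an arm of $B$, let $1=\delta_0<\delta_1<\cdots$ be the absolute determinants of its initial segments. The differences $\delta_{j+1}-\delta_j$ are nondecreasing. Contracting the first $i$ curves increases the square of $B_0$ by $\sum_{j\leq i}1/(\delta_{j-1}\delta_j)$. Contracting all the arms gives it square $\eta$.

Put $\Lambda=43N^2$, and truncate each arm at the last $i$ with $\delta_i\leq\Lambda$. If any terms of the sum are omitted, their total is at most
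\[\frac1{\delta_i(\delta_{i+1}-\delta_i)}\leq\frac1{\delta_{i+1}-1}\leq\frac1\Lambda.\]
Let $H_0$ be the projection of $B_0$ orthogonal to the truncated arms. It is a positive combination of $B_0$ and these curves, and $H_0^2=H_0\cdot B_0\geq \eta-d/\Lambda>0$. So $H_0$ is nef. There are finitely many possible truncated configurations, by Lemma \ref{lemm:centre}. By Theorem \ref{theo:SW}, a bounded multiple of $H_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:star}]
Apply Section \ref{sct:bad} to $(Z,B)$ and $H$. Since $H\cdot B_0>0$, the curve $B_0$ is a base curve. Suppose that $a$ strictly decreases along $B_0,B_1,\ldots,B_r$ in an arm. We claim that all these curves have depth at most $T_0$.

If not, let $B_{i+1}$ be the first of greater depth. It is simple, and $B_i$ supports it by Lemma \ref{lemm:nest}(1). By \eqref{eq:rec}, the difference $a(B_{i+1})-a(B_i)$ equals $1$ or the coefficient of its other support. This is positive, a contradiction. The claim and Corollary \ref{coro:depth} bound $r$.
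\end{proof}

\section{Degenerations}\label{sct:alg}

For Milnor fibres, the bound on the size is automatic. We use two facts about a projective dlt surface pair $(Z,\Delta)$ with $\Delta$ reduced and $K_Z+\Delta$ nef.
\begin{enumerate}
\item[(i)] $(K_Z+\Delta)^2\leq3e(Z\setminus\Delta)$. This is the logarithmic Bogomolov--Miyaoka--Yau inequality \cite{La}.
\item[(ii)] There is a universal $\beta<1$ such that, if $K_Z+\Delta$ is big, then $K_Z+\beta\Delta$ is pseudoeffective \cite{AM,HMX}. In that case $(1-\beta)(K_Z+\Delta)\cdot\Delta\leq(K_Z+\Delta)^2$.
\end{enumerate}

\begin{prop}\label{prop:size}
If a normal surface singularity $(W,x)$ has a $\QQ$-Gorenstein smoothing with Milnor fibre $M$, then its size is bounded in terms of $e(M)$.
\end{prop}
\begin{proof}
We may assume that it is not log canonical. Let $W^c\to W$ be the log canonical modification, with reduced exceptional curve $\Theta=\sum\Theta_j$. Let $-\lambda_j<0$ be the log discrepancy of $\Theta_j$, and put $\chi_j=(K+\Theta)\cdot\Theta_j>0$. By adjunction, $-\chi_j$ is the Euler characteristic of a punctured orbifold curve, so $\chi_j\geq1/42$.

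By the classification of log canonical pairs \cite[\S4.1]{KM}, the resolution has a chain, possibly empty or ending in a fork, over each orbifold point or puncture. By \eqref{eq:adj}, no log discrepancy on these is less than $-\max\lambda_j$. So it suffices to bound $\sum\chi_j$ and $\sum\lambda_j\chi_j$. The second sum is Wahl's characteristic number \cite{Wa}.

After a base change, let $f\colon\mathcal Y\to\mathcal W$ be a relative minimal model of a semistable resolution of the smoothing \cite[Chapter 7]{KM}. Write its central fibre as $W'+\sum Z_i$, where $W'$ is the transform of $W$, and let $\Delta_i\subset Z_i$ be the double curve. Put $G=f^*K_{\mathcal W}-K_{\mathcal Y}$. This is nonzero, since $W$ is not log canonical. As $-G$ is $f$-nef, $G$ is effective with support $f^{-1}(x)$ \cite[Lemma 3.39]{KM}. So the double curve of $W'$ is its whole exceptional curve, and this pair is crepant over $(W^c,\Theta)$. The identity $G^2\cdot(W'+\sum Z_i)=0$ and (i) give
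\[\sum\lambda_j\chi_j=\sum(K_{Z_i}+\Delta_i)^2\leq3\sum e(Z_i\setminus\Delta_i).\]

The number $e(M)$ is the integral over $f^{-1}(x)$, with respect to Euler characteristic, of the Euler characteristics of the local Milnor fibres. Along the double curves the family is locally $xyz=t$ or a cyclic quotient of $xy=t$ \cite{Ka}, and the integrand is zero. Elsewhere the integrand is $1$, except at finitely many quotient singularities, where it is at least $1$. Hence $\sum\lambda_j\chi_j\leq3e(M)$.

On the relative canonical model of $\mathcal Y$, the fibre over $x$ is the union of the images of those $Z_i$ with $K_{Z_i}+\Delta_i$ big. Each $\Theta_j$ is glued to a double curve of one of them. By (ii), $(1-\beta)\sum\chi_j\leq3e(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:alg}]
Embed the family in projective space by $|rK|$, and let $X$ be a nearby smooth fibre. A multiple $\omega$ of the Fubini--Study form has $[\omega]=K_X$. The intersection $M$ of $X$ with a small ball about the singular point is a Liouville domain. By Gray's theorem, its boundary is contactomorphic to the link. Noether's inequality bounds the Betti numbers of $X$ in terms of $K_X^2$. By Mayer--Vietoris $e(M)\leq1+b_2(X)+b_1(\partial M)$, so the size is bounded by Proposition \ref{prop:size}. Now apply Theorem \ref{theo:main}.
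\end{proof}

\section{Two nodes}\label{sct:example}

We prove Theorem \ref{theo:example} by taking triple covers of degenerate planes. Take a solution of the Markov equation $4+b^2+p^2=6bp$ with $5\leq b<p$. These form the infinite sequence $(b,p)=(5,29),(29,169),\ldots$. Both numbers are odd and prime to $3$, and $p>3b$. Put $q=(p+3b)/2$. Neither $q$ nor $p-q$ is divisible by $3$. Since $4(pq-1)\equiv b^2$ modulo $p^2$, the plane $\PP(4,b^2,p^2)$ has a Wahl singularity $\frac1{p^2}(1,pq-1)$.

\subsection{The branch curve}

There are no local-to-global obstructions to $\QQ$-Gorenstein deformations of this weighted plane \cite{HP}. Smooth its other two singular points, obtaining a surface $\Sigma$ which in turn smooths to $\PP^2$. By Kawamata--Viehweg vanishing, sections of $-K$ and $-2K$ extend in these families.

In particular, the toric boundary deforms to a curve $\Gamma\in|-K_\Sigma|$ with $(\Sigma,\Gamma)$ log canonical. We claim that $\Gamma$ is irreducible. Near a smoothed point, of index $r\geq2$, the family is the quotient of $xy=z^r+t$ by $\mu_r$, and the curve is $z=t\varphi(x,y,t)$. Here $\varphi$ vanishes at $x=y=0$, because $z$ has nonzero weight. The curve $xy-t^r\varphi^r=t$ is smooth for small $t\neq0$. So two of the three corners of the toric boundary are smoothed, which proves the claim.

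Let $C=C_1+\cdots+C_\ell$ be the chain on the minimal resolution $\tilde\Sigma$. Its log discrepancies are $r_j/p$, where $0<r_j<p$, $r_1=q$ and $r_\ell=p-q$. Consecutive $r_j$ are coprime, by \eqref{eq:adj}. The log discrepancies of the $C_j$ with respect to $(\Sigma,\Gamma)$ are integers in $[0,1)$, so they vanish. Thus the proper transform $\tilde\Gamma$ lies in $|-K-C|$. It is a smooth rational curve which meets $C$ once at each end, and $\tilde\Gamma^2=9-(r_1+r_\ell)/p=8$. Since $\tilde\Sigma$ is rational, $|\tilde\Gamma|$ has no base points.

Choose a smooth $\tilde B\in|2\tilde\Gamma|$ transverse to $C$, and let $B\in|-2K_\Sigma|$ be its image. The pullback of $B$ is $\tilde B+\sum(2r_j/p)C_j$.

\subsection{The degeneration}

Let $\mathcal S$ be a $\QQ$-Gorenstein smoothing of $\Sigma$. Let $\mathcal L$ be a Weil divisor on $\mathcal S$ extending the class of a line, so that $3\mathcal L\sim-K_{\mathcal S}$ near $\Sigma$. Extend $B$ to a member of $|6\mathcal L|$ whose general fibre is a smooth sextic curve. It defines a cyclic cover
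\[\pi\colon\mathcal X=\operatorname{Spec}\big(\mO\oplus\mO(-2\mathcal L)\oplus\mO(-4\mathcal L)\big)\to\mathcal S.\]
The class $K_{\mathcal X}=\pi^*(K_{\mathcal S}+4\mathcal L)=\pi^*\mathcal L$ is $\QQ$-Cartier and relatively ample. The general fibre is a smooth surface $w^3=f_6(x,y,z)$ in $\PP(1,1,1,2)$.

Since $\mathcal S$ is log terminal, $\mathcal X$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. So its central fibre $W$ is Cohen--Macaulay. It is smooth away from the single point over the Wahl singularity, and is therefore normal. The class of $\mathcal L$ has order $p$ in the local class group $\ZZ/p^2$ of $\Sigma$. Pullback is injective on this group because $3\nmid p$. So $K_W$ has index $p$.

\subsection{The singularity}

Normalise $\tilde\Sigma$ in the function field of $W$. This cover is branched along $\tilde B$ and along those $C_j$ with $3\nmid r_j$. These include both ends of the chain, and at least one of any two adjacent curves. An unbranched $C_j$ therefore has exactly two branch points. So the preimage of $C$ is a chain of smooth rational curves.

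The cover has cyclic quotient singularities where two branch curves cross. Resolving them minimally gives a good resolution of $W$. Its exceptional curve $\Theta$ is a tree of rational curves, consisting of a chain with two arms at each end.

With respect to $(\Sigma,\frac23B)$, the curve $C_j$ has log discrepancy $-r_j/(3p)$. The curve above it therefore has log discrepancy $-r_j/p$ or $-r_j/(3p)$ over $W$. The log discrepancy of any other curve of $\Theta$ is a combination of those of the two crossing branches, with nonnegative coefficients of sum at most $1$. Here the curve above $\tilde B$ has log discrepancy $1$. So all log discrepancies lie in $(-1,1]$. Passing to the minimal good resolution, we see that there are at most two nodes and that the size is at most $6$.

Since all log discrepancies on $\Theta$ exceed $-1$, a holomorphic 2-form on a punctured neighbourhood of the singular point has at most simple poles along $\Theta$. Its residue is a section of the dualising sheaf of a tree of rational curves, and so vanishes. Thus every such form extends over the resolution, which means that the singularity is rational. This proves Theorem \ref{theo:example}.\qed

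\begin{thebibliography}{BPSS}
\bibitem[Al]{Al} V. Alexeev, {\em Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).
\bibitem[AM]{AM} V. Alexeev and S. Mori, {\em Bounding singular surfaces of general type}, in Algebra, Arithmetic and Geometry with Applications, Springer, 2004.
\bibitem[BPSS]{BPSS} M. Beke, H. Park, D. Shin and A. Stipsicz, {\em Normal complex surface singularities with rational homology disk smoothings}, arXiv:2610.20991.
\bibitem[BS]{BS} M. Bhupal and A. Stipsicz, {\em Weighted homogeneous singularities and rational homology disk smoothings}, Amer. J. Math. 133 (2011).
\bibitem[CU1]{CU1} M. Canedo and G. Urz\'ua, {\em Rational homology disk degenerations of elliptic surfaces}, arXiv:2605.06668.
\bibitem[CU2]{CU2} M. Canedo and G. Urz\'ua, {\em Degenerations of the complex projective plane with only rational singularities}, arXiv:2607.19348.
\bibitem[CNP]{CNP} C. Caubel, A. N\'emethi and P. Popescu-Pampu, {\em Milnor open books and Milnor fillable contact 3-manifolds}, Topology 45 (2006).
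\bibitem[ES]{ES} J. D. Evans and I. Smith, {\em Bounds on Wahl singularities from symplectic topology}, arXiv:1708.02268.
\bibitem[HP]{HP} P. Hacking and Y. Prokhorov, {\em Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).
\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, {\em ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem[Ka]{Ka} Y. Kawamata, {\em Semistable minimal models of threefolds in positive or mixed characteristic}, J. Algebraic Geom. 3 (1994).
\bibitem[Kh]{Kh} T. Khodorovskiy, {\em Bounds on embeddings of rational homology balls in symplectic 4-manifolds}, preprint, 2013.
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, {\em Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.
\bibitem[La]{La} A. Langer, {\em Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. 86 (2003).
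\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, {\em Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).
\bibitem[MO]{MO} D. McDuff and E. Opshtein, {\em Nongeneric $J$-holomorphic curves and singular inflation}, Algebr. Geom. Topol. 15 (2015).
\bibitem[PS]{PS} H. Park and D. Shin, {\em Positivity of Wahl defects and specialization of reflexive powers of the canonical sheaf}, arXiv:2610.21092.
\bibitem[Pi]{Pi} H. Pinkham, {\em Deformations of normal surface singularities with $\mathbf C^*$ action}, Math. Ann. 232 (1978).
\bibitem[Ra]{Ra} J. Rana, {\em A boundary divisor in the moduli spaces of stable quintic surfaces}, Internat. J. Math. 28 (2017).
\bibitem[RU]{RU} J. Rana and G. Urz\'ua, {\em Optimal bounds for T-singularities in stable surfaces}, Adv. Math. 345 (2019).
\bibitem[Ri]{Ri} O. Riemenschneider, {\em Deformationen von Quotientensingularit\"aten (nach zyklischen Gruppen)}, Math. Ann. 209 (1974).
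\bibitem[SSW]{SSW} A. Stipsicz, Z. Szab\'o and J. Wahl, {\em Rational blowdowns and smoothings of surface singularities}, J. Topol. 1 (2008).
\bibitem[Ta]{Ta} C. H. Taubes, {\em $SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).
\bibitem[Wa]{Wa} J. Wahl, {\em A characteristic number for links of surface singularities}, J. Amer. Math. Soc. 3 (1990).
\end{thebibliography}

\end{document}
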